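\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Littlewood's conjecture in non-Abelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that $G$ is a torsion-free group and $A \subset G$ is finite. We show that the Fourier algebra norm of $1_A$ is $\Omega(\log |A|)$, and that the best asymptotic constant is the same as in the integers. In an arbitrary group the bound holds with $|A|$ divided by the largest number of elements of $A$ in a coset of a finite subgroup.
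\end{abstract}

\maketitle

\section{Introduction}\label{sec.intro}

Suppose that $G$ is a discrete group and $f:G \to \C$ is finitely supported. The \textbf{algebra norm} $\|f\|_{A(G)}$ is the trace norm of convolution by $f$ in the group von Neumann algebra; details are in \S\ref{sec.not}. When $G=\Z$ it equals $\int_0^1|\sum_n f(n)e^{2\pi i n\theta}|d\theta$. Our starting point is the following conjecture of Littlewood, proved independently by Konyagin and by McGehee, Pigno and Smith.

\begin{theorem}[\cite{Kon81,MPS81}]\label{thm.mps}
Suppose that $A \subset \Z$ is finite and non-empty. Then $\|1_A\|_{A(\Z)}=\Omega(\log 2|A|)$.
\end{theorem}

Arithmetic progressions show that this is the right order. The statement makes sense in every group, and it has one evident obstruction: a coset of a finite subgroup has algebra norm $1$. The question is whether there are any others, and in particular whether Theorem \ref{thm.mps} holds in all torsion-free groups.

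This question belongs to the quantitative study of idempotents. Cohen \cite{Coh60}, in the paper giving the first non-trivial bound for Littlewood's problem, showed that in Abelian groups sets of finite norm are built from finitely many cosets. Host \cite{Hos86} extended this to all groups. Green and Sanders \cite{GS08} bounded the number of cosets in terms of the norm $M$ in the Abelian case, and progressions show that no bound better than $\exp(O(M))$ is possible. For finite non-Abelian groups Sanders obtained a bound of iterated tower type \cite{San11}, and later a triply exponential one \cite{San21}. There are recent analogues for Schur multipliers, due to Balla, Hambardzumyan and Tomon \cite{BHT25} and to Beke, Goh, Hatami, Jaffe and Naylor \cite{BGHJN26}, with bounds exponential in a higher power of $M$. Bounds of that shape correspond to a fractional power of $\log|A|$. The theorem of Breuillard, Green and Tao \cite{BGT12} can be used to show that $\|1_A\|_{A(G)}$ tends to infinity with $|A|$ in torsion-free groups, but it gives no rate.

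We shall prove the bound of the correct order.

\begin{theorem}\label{thm.mainintro}
Suppose that $G$ is a group and $A \subset G$ is finite and non-empty, and write $m$ for the largest number of elements of $A$ in a coset of a finite subgroup of $G$. Then
\begin{equation*}
\|1_A\|_{A(G)}=\Omega\left(\log \frac{2|A|}{m}\right).
\end{equation*}
In particular, if $G$ is torsion-free then $\|1_A\|_{A(G)}=\Omega(\log 2|A|)$.
\end{theorem}

The implied constant is absolute. The set $\{1,\dots,n\}\times H$ in $\Z \times H$, with $H$ finite, shows that the dependence on both $|A|$ and $m$ is sharp. The theorem has no content when $G$ is finite, so it does not address the Littlewood problem modulo a prime \cite{GK09}.

In torsion-free groups we can also match the constant.

\begin{theorem}\label{thm.const}
Suppose that $c>0$ is such that $\|1_A\|_{A(\Z)} \geq (c-o(1))\log|A|$ for finite $A \subset \Z$ as $|A| \to \infty$. Then $\|1_A\|_{A(G)} \geq (c-o(1))\log |A|$ for finite subsets $A$ of torsion-free groups $G$, uniformly in $G$.
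\end{theorem}

Bloom and Green \cite{BG26} have shown that $c=0.17$ is allowed. A recent preprint of Alsalem \cite{Als26} obtains $c=4/\pi^2$, the value attained by progressions, and with that input Theorem \ref{thm.const} is asymptotically sharp in every non-trivial torsion-free group. Nothing below depends on either paper.

Both theorems come from a structural result. We call $f:G \to \C$ \textbf{admissible} if its support is finite and non-empty and $|f(x)| \geq 1$ on that support.

\begin{theorem}\label{thm.main}
Suppose that $G$ is a group and $f:G \to \C$ is admissible, with support $A$ and $\|f\|_{A(G)} \leq M$. Then
\begin{enumerate}
\item there is a finite subgroup $H \leq G$ and some $x \in G$ such that
\begin{equation*}
|A \cap xH| \geq \exp(-O(M))|A|;
\end{equation*}
\item if $G$ is torsion-free, there is an Abelian subgroup $H \leq G$ and some $x \in G$ such that
\begin{equation*}
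|A \cap xH| \geq \exp(-O(\log^{O(1)}2M))|A|.
\end{equation*}
\end{enumerate}
\end{theorem}

Since $\|f\|_{\ell_\infty} \leq \|f\|_{A(G)}$, part (1) shows that a finitely supported integer-valued function of norm at most $M$ on a torsion-free group is a signed sum of $\exp(O(M))$ point masses. This is the optimal form of the idempotent theorem for the Fourier algebras of such groups.

\begin{proof}[Proof of Theorem \ref{thm.mainintro}]
Put $M:=\|1_A\|_{A(G)}\geq 1$. Part (1) of Theorem \ref{thm.main} gives $m \geq \exp(-O(M))|A|$, and we take logarithms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.const}]
We may assume that $\|1_A\|_{A(G)} \leq c\log|A|$. Part (2) of Theorem \ref{thm.main} then gives an Abelian subgroup $H$ and some $x$ for which $A':=x^{-1}A \cap H$ has size $|A|^{1-o(1)}$. We may take $H$ to be generated by $A'$, so that $H \cong \Z^d$. Restricting to a coset does not increase the norm, so $\|1_A\|_{A(G)} \geq \|1_{A'}\|_{A(\Z^d)}$.

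For large $q$ the map $n \mapsto n_1+qn_2+\dots+q^{d-1}n_d$ is injective on $A'$. As $q \to \infty$ the curves $\theta \mapsto (\theta,q\theta,\dots,q^{d-1}\theta)$ equidistribute in $\T^d$, so the norm of the image of $A'$ in $\Z$ tends to $\|1_{A'}\|_{A(\Z^d)}$. Hence $\|1_{A'}\|_{A(\Z^d)} \geq (c-o(1))\log|A'|$.
\end{proof}

Our strategy comes from Sanders' work on the equation $xz=y^2$ \cite{San17}. There the Bohr sets of Abelian arguments are replaced by \emph{multiplicative systems}: nested symmetric neighbourhoods of the identity, produced by Croot--Sisask sampling \cite{CS10}, whose logarithmic density is polylogarithmic in the data. That efficiency is what makes them useful here. A set of norm $M$ correlates with an $M^{O(1)}$-approximate group, so a system of this kind costs only $\exp(\log^{O(1)}2M)$, which is negligible beside $\exp(M)$.

In \S\ref{sec.sys} we build such a system with an additional closure property for commutators. In \S\ref{sec.lb} we prove two lower bounds for the norm, one for ordered groups and one for the Heisenberg group. These are combined in \S\ref{sec.pf} to give Theorem \ref{thm.main}.

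\section{Notation}\label{sec.not}

We write $\T:=\R/\Z$ and $e(\theta):=e^{2\pi i\theta}$, and $\|\theta\|_\T$ for the distance from $\theta$ to $0$. Commutators are $[g,h]:=g^{-1}h^{-1}gh$. All implied constants are absolute.

The left regular representation on $\ell_2(G)$ is $\lambda(g)\xi(x):=\xi(g^{-1}x)$, and for finitely supported $f$ we put $\lambda(f):=\sum_g f(g)\lambda(g)$. The norm of a vector is $\|\cdot\|$ and that of an operator is $\|\cdot\|_\op$. The von Neumann algebra generated by $\lambda(G)$ has the trace $\tau(F):=\langle F\delta_1,\delta_1\rangle$, and for $F$ in this algebra we write
\begin{equation*}
\|F\|_p:=\tau(|F|^p)^{1/p} \quad\text{and}\quad \wh{F}(g):=\tau(F\lambda(g)^{-1}).
\end{equation*}
These norms obey H\"older's inequality, and $\|F\|_2^2=\sum_g|\wh{F}(g)|^2$ and $|\wh{F}(g)| \leq \|F\|_1$. We say that $F$ is \textbf{supported on} a set if $\wh{F}$ is. The algebra norm, introduced by Eymard \cite{Eym64}, is
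\begin{equation*}
\|f\|_{A(G)}:=\|\lambda(f)\|_1.
\end{equation*}

We need three standard facts about it. First, it is translation invariant. Secondly, $\|f|_H\|_{A(H)} \leq \|f\|_{A(G)}$ for $H \leq G$, because the conditional expectation onto the algebra of $H$ contracts $\|\cdot\|_1$. Thirdly, polar decomposition gives $v,w \in \ell_2(G)$ with
\begin{equation}\label{eqn.coeff}
f(g)=\langle \lambda(g)v,w\rangle \text{ for all } g \in G, \quad\text{and}\quad \|v\|\|w\|=\|f\|_{A(G)}.
\end{equation}

A \textbf{symmetric neighbourhood of the identity} is a set $X=X^{-1}$ containing $1$. A \textbf{$K$-approximate group} is a finite symmetric neighbourhood of the identity $B$ such that $B^2$ is covered by $K$ left translates of $B$. It satisfies $|B^n| \leq K^{n-1}|B|$ for all $n \in \N$.

\section{Contracting systems}\label{sec.sys}

A \textbf{length} on $G$ is a function $\ell:G \to [0,\infty)$ with $\ell(1)=0$, $\ell(g^{-1})=\ell(g)$ and $\ell(gh) \leq \ell(g)+\ell(h)$. Its balls
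\begin{equation*}
N(\rho):=\{g \in G:\ell(g) \leq \rho\}
\end{equation*}
are nested symmetric neighbourhoods of the identity with $N(\rho)N(\rho') \subset N(\rho+\rho')$. They will play the part of the multiplicative systems of \cite{San17}. Given $L \geq 1$ we say that they form an \textbf{$L$-contracting system} if $N(1/L)$ is finite and
\begin{equation*}
\ell([g,h]) \leq L\,\ell(g)\ell(h) \text{ for all } g,h \in N(1/L).
\end{equation*}
This property is preserved when $L$ is increased.

\begin{example}[Subgroups]
If $H \leq G$ is finite then $\ell:=1-1_H$ gives a $2$-contracting system with $N(1/2)=H$.
\end{example}

\begin{example}[Unitary groups]
If $G$ is a finite group of unitary matrices then $\ell(g):=\|g-1\|_\op$ gives a $2$-contracting system, because
\begin{equation*}
gh-hg=(g-1)(h-1)-(h-1)(g-1).
\end{equation*}
This identity drives the Bieberbach--Frobenius proof of Jordan's theorem, and we shall use it too.
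\end{example}

Breuillard, Green and Tao \cite{BGT12}, following Gleason, showed that approximate groups carry lengths with a commutator estimate of this type. Their argument goes through an ultraproduct and is ineffective. We need $L$ to be explicit and small, so we give a different construction.

\begin{proposition}\label{prop.sys}
Suppose that $B \subset G$ is a $K$-approximate group. Then there is some $L=O(\log^{O(1)}2K)$ and an $L$-contracting system such that
\begin{enumerate}
\item $|N(1/L)| \leq 16K^4|B|$;
\item for all $\rho \in (0,1]$, every non-empty $Y \subset B$ has a subset $Y'$ with $|Y'| \geq (\rho/2)^L|Y|$ and $Y'^{-1}Y' \subset N(\rho)$.
\end{enumerate}
\end{proposition}

We begin from the lemma which generates the systems in \cite[\S3]{San17}, in its version for infinite groups. It is a consequence of the Croot--Sisask lemma.

\begin{lemma}[{\cite[Proposition 4.1]{San12}}]\label{lem.cs}
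Suppose that $B \subset G$ is a $K$-approximate group and $n \in \N$. Then there is a symmetric neighbourhood of the identity $X$ with $X^n \subset B^4$ and $|X| \geq \exp(-O(n^2\log^22K))|B|$.
\end{lemma}

We now fix some data for the proof of Proposition \ref{prop.sys}, during which $\ell_2(G)$ is taken to be real. Apply Lemma \ref{lem.cs} with some $n=O(\log 2K)$ such that $(5/4)^n>K^4$. Since $|X^nB| \leq K^4|B|$, there is some $0\leq j<n$ for which $C:=X^jB$ has $|XC| \leq \frac54|C|$. Note that $B \subset C \subset B^5$. Put
\begin{equation*}
v:=|C|^{-1/2}1_C \quad\text{and}\quad v_x:=\lambda(x)v.
\end{equation*}
These are unit vectors, and $\langle v_x,v\rangle \geq 3/4$ for $x \in X$ because $xC \cup C \subset XC$.

Choose an even integer $k=O(\log^42K)$, larger than a suitable absolute constant, with $(9/8)^k \geq |C|/|X|$ and $2^k \geq K$. For $\xi \in \ell_2(G)$ put $S\xi(x):=\langle v_x,\xi\rangle$. Then
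\begin{equation*}
\|S\xi\|_{\ell_\infty} \leq \|\xi\| \quad\text{and}\quad \|S\xi\|_{\ell_2} \leq \|v\|_{\ell_1}\|\xi\|=|C|^{1/2}\|\xi\|.
\end{equation*}
Define
\begin{equation*}
\Psi:=\sup\{\|S\xi\|_{\ell_k}^k:\|\xi\|=1\}.
\end{equation*}
This is finite, and taking $\xi=v$ gives
\begin{equation}\label{eqn.psi}
\Psi \geq (3/4)^k|X| \geq (2/3)^k|C|.
\end{equation}
The plan is to study a vector $u$ attaining this supremum. All its translates are also extremal, and this will force the orbit of $u$ to be locally close to a space of dimension $O(k)$.

\begin{lemma}[An extremal vector]\label{lem.ext}
There is a unit vector $u \geq 0$ such that $c:=Su$ satisfies
\begin{equation*}
\sum_x c(x)^k=\Psi,\qquad c(1) \geq \frac12,\qquad \sum_x c(x)^{k-2} \leq 4\Psi,
\end{equation*}
and
\begin{equation}\label{eqn.el}
u=\Psi^{-1}\sum_x c(x)^{k-1}v_x.
\end{equation}
\end{lemma}

\begin{proof}
Let $(\xi_n)_n$ be a maximising sequence of unit vectors. Since $v \geq 0$ we may assume $\xi_n \geq 0$. Since $S$ commutes with left translation we may assume that $S\xi_n$ is largest at $1$. Passing to a subsequence, $\xi_n$ converges weakly to some $u \geq 0$, so $S\xi_n \to c:=Su$ pointwise. We have $\|S\xi_n\|_{\ell_k}^k \leq S\xi_n(1)^{k-2}|C|$, and so (\ref{eqn.psi}) gives
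\begin{equation*}
c(1) \geq (2/3)^{k/(k-2)} \geq 1/2.
\end{equation*}
In particular $u \neq 0$.

Now $\|\xi_n-u\|^2 \to 1-\|u\|^2$. The Brezis--Lieb lemma \cite{BL83} tells us that $\|S\xi_n\|_{\ell_k}^k-\|S\xi_n-c\|_{\ell_k}^k \to \|c\|_{\ell_k}^k$, whence
\begin{equation*}
\Psi \leq \Psi\left(\|u\|^k+(1-\|u\|^2)^{k/2}\right).
\end{equation*}
As $k>2$ this forces $\|u\|=1$. Thus $\xi_n \to u$ in norm and $u$ attains the supremum. Equation (\ref{eqn.el}) is the Lagrange condition, the multiplier being found by pairing with $u$.

Finally, by H\"older's inequality and (\ref{eqn.psi}),
\begin{equation*}
\sum_x c(x)^{k-2} \leq \Psi^{\frac{k-4}{k-2}}|C|^{\frac{2}{k-2}} \leq (3/2)^{\frac{2k}{k-2}}\Psi \leq 4\Psi. \qedhere
\end{equation*}
\end{proof}

\begin{lemma}[A tangent space]\label{lem.tan}
There is an orthogonal projection $P$ of rank at most $16k$ with $Pu=u$ such that, for all $g \in G$ and with $\Delta:=\lambda(g)u-u$,
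\begin{equation*}
\|(1-P)\Delta\| \leq k^2\|\Delta\|^2 \quad\text{and}\quad \|(1-P)\lambda(g)P\|_\op \leq 68k^3\|\Delta\|.
\end{equation*}
\end{lemma}

\begin{proof}
For $\xi$ in the closed unit ball define a positive operator $R(\xi)$ by
\begin{equation*}
R(\xi)\zeta:=\Psi^{-1}\sum_x S\xi(x)^{k-2}\langle \zeta,v_x\rangle v_x.
\end{equation*}
Then $R(\lambda(g)\xi)=\lambda(g)R(\xi)\lambda(g)^{-1}$. By Lemma \ref{lem.ext}, the operator $R:=R(u)$ has (ordinary) trace at most $4$, and $Ru=u$.

H\"older's inequality and the definition of $\Psi$ give
\begin{equation*}
\sum_x|S\xi(x)|^{k-3}|S\eta(x)||S\zeta(x)|^2 \leq \Psi\|\xi\|^{k-3}\|\eta\|\|\zeta\|^2
\end{equation*}
for all $\xi,\eta,\zeta$. Differentiating along a segment, we conclude that
\begin{equation}\label{eqn.lip}
\|R(\xi)-R(\xi')\|_\op \leq k\|\xi-\xi'\| \text{ whenever } \|\xi\|,\|\xi'\| \leq 1.
\end{equation}

At most $16k$ eigenvalues of $R$ exceed $1/4k$. Hence $(1/4k,1/2k)$ contains an interval $(\beta',\beta)$ of length at least $1/68k^2$ which is free of eigenvalues. Let $P$ be the spectral projection of $R$ for $[\beta,\infty)$, and put $Q:=1-P$. Then $P$ has rank at most $16k$, $Pu=u$, and $\|RQ\|_\op \leq \beta' \leq 1/2k$.

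The map $\xi \mapsto R(\xi)\xi$ has derivative $(k-1)R(\xi)$, and it fixes both $u$ and $\lambda(g)u$. Therefore
\begin{equation*}
\Delta=(k-1)\int_0^1R(u+t\Delta)\Delta\,dt,
\end{equation*}
and (\ref{eqn.lip}) gives $\|\Delta-(k-1)R\Delta\| \leq \frac12k^2\|\Delta\|^2$. Applying $Q$ we get
\begin{equation*}
\|Q\Delta\| \leq \tfrac12\|Q\Delta\|+\tfrac12k^2\|\Delta\|^2,
\end{equation*}
which is the first estimate.

The second is the usual perturbation bound across a spectral gap \cite{DK70}. Put $Z:=Q\lambda(g)P$. Then $\|ZR\|_\op \geq \beta\|Z\|_\op$ and $\|RZ\|_\op \leq \beta'\|Z\|_\op$, while
\begin{equation*}
ZR-RZ=Q\left(R(\lambda(g)u)-R\right)\lambda(g)P.
\end{equation*}
By (\ref{eqn.lip}) it follows that $(\beta-\beta')\|Z\|_\op \leq k\|\Delta\|$.
\end{proof}

Next we need many elements which hardly move $u$. This is the sampling argument of Croot and Sisask, applied to (\ref{eqn.el}).

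\begin{lemma}[Almost periods]\label{lem.samp}
Suppose that $8(3/4)^{k/4} \leq \epsilon \leq 1$ and $Y \subset B$ is non-empty. Then there is $Y' \subset Y$ with $|Y'| \geq \exp(-O(k\epsilon^{-2}))|Y|$ and
\begin{equation*}
\|\lambda(g)u-\lambda(h)u\| \leq \epsilon \text{ for all } g,h \in Y'.
\end{equation*}
\end{lemma}

\begin{proof}
Put $a(x):=c(x)^{k-1}/\Psi$, so that $u=\sum_xa(x)v_x$. Since $0 \leq c \leq 1$ we have $0 \leq a \leq 1/\Psi$ and $\sum_xa(x) \geq 1$. By Cauchy--Schwarz and Lemma \ref{lem.ext} we also have $\sum_xa(x) \leq 2$.

We first localise $a$ to $D:=CC^{-1} \subset B^{10}$. If $x \notin D$ then $\langle v_x,v\rangle=0$, so $S(u-c(1)v)(x)=c(x)$. Moreover $\|u-c(1)v\|^2=1-c(1)^2 \leq 3/4$. The definition of $\Psi$ then gives $\sum_{x \notin D}c(x)^k \leq (3/4)^{k/2}\Psi$, and by Cauchy--Schwarz
\begin{equation*}
\sum_{x \notin D}a(x) \leq 2(3/4)^{k/4} \leq \epsilon/4.
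\end{equation*}
Thus $u_0:=\sum_{x \in D}a(x)v_x$ is within $\epsilon/4$ of $u$, and $\sigma:=\sum_{x \in D}a(x)$ lies in $[1/2,2]$.

Let $s:=\lceil 128\epsilon^{-2}\rceil$, and for $\mathbf{x} \in G^s$ put $V(\mathbf{x}):=\sigma s^{-1}\sum_iv_{x_i}$. If the $x_i$ are sampled independently from $D$ with law $a/\sigma$, then $V(\mathbf{x})$ has mean $u_0$ and $\mathbb{E}\|V(\mathbf{x})-u_0\|^2 \leq 4/s$. By Markov's inequality the set
\begin{equation*}
\mathcal{L}:=\{\mathbf{x} \in D^s:\|V(\mathbf{x})-u\| \leq \epsilon/2\}
\end{equation*}
has probability at least $1/2$. No tuple has probability more than $(2/\Psi)^s$, so $|\mathcal{L}| \geq \frac12(\Psi/2)^s$.

For $g \in Y$ the diagonal translate $g\mathcal{L}$ consists of tuples with entries in $B^{11}$. Hence some tuple $\mathbf{y}$ lies in $g\mathcal{L}$ for at least
\begin{equation*}
\frac{|\mathcal{L}||Y|}{|B^{11}|^s} \geq \frac12\left(\frac{(2/3)^k}{2K^{10}}\right)^s|Y| \geq \exp(-O(ks))|Y|
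\end{equation*}
elements $g \in Y$, where we have used (\ref{eqn.psi}). Each such $g$ has $\|\lambda(g)u-V(\mathbf{y})\| \leq \epsilon/2$, and we let $Y'$ be the set of them.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.sys}]
With $P$ as in Lemma \ref{lem.tan}, define
\begin{equation*}
\ell(g):=\|(\lambda(g)-1)P\|_\op \quad\text{and}\quad \Lambda:=137k^3.
\end{equation*}
Since $\lambda$ is unitary, $\ell$ is a length, and
\begin{equation*}
\ell(g)=\|P(\lambda(g)-1)\|_\op, \qquad \ell(g^{-1}h)=\|(\lambda(h)-\lambda(g))P\|_\op.
\end{equation*}
Since $Pu=u$ we also have $\|\lambda(g)u-u\| \leq \ell(g)$.

If $g \in N(1/4)$ then $c(g^{-1})=\langle v,\lambda(g)u\rangle \geq c(1)-1/4 \geq 1/4$. As $\|c\|_{\ell_2}^2 \leq |C|$, it follows that $|N(1/4)| \leq 16K^4|B|$. This gives (1) once $L \geq 4$.

The main point is that, near the identity, $\ell$ is controlled by the finite-dimensional compression $P\lambda(g)P$. Suppose that $y \in N(1/\Lambda)$ and put $\Delta:=\lambda(y)u-u$. Lemma \ref{lem.tan} gives $\|(1-P)\Delta\| \leq \|\Delta\|/2$, so
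\begin{equation*}
\|\Delta\| \leq 2\|P\Delta\| \leq 2\|P(\lambda(y)-1)P\|_\op.
\end{equation*}
By the second estimate in that lemma,
\begin{equation*}
\ell(y) \leq \|P(\lambda(y)-1)P\|_\op+68k^3\|\Delta\| \leq \Lambda\|P(\lambda(y)-1)P\|_\op.
\end{equation*}
Apply this to $y=g^{-1}h$, where $g,h \in N(1/2\Lambda)$. We have
\begin{equation*}
P(\lambda(y)-1)P=P(\lambda(h)-\lambda(g))P+P(\lambda(g^{-1})-1)(\lambda(h)-\lambda(g))P,
\end{equation*}
and the last term has norm at most $\ell(g)\ell(y) \leq \ell(y)/2\Lambda$. Rearranging,
\begin{equation}\label{eqn.key}
\ell(g^{-1}h) \leq 2\Lambda\|P(\lambda(h)-\lambda(g))P\|_\op \text{ for all } g,h \in N(1/2\Lambda).
\end{equation}

If $g,h \in N(1/4\Lambda)$ then (\ref{eqn.key}) applies to the pair $hg,gh$. Also
\begin{equation*}
\lambda(gh)-\lambda(hg)=(\lambda(g)-1)(\lambda(h)-1)-(\lambda(h)-1)(\lambda(g)-1),
\end{equation*}
and so
\begin{equation*}
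\ell([g,h]) \leq 2\Lambda\|P(\lambda(gh)-\lambda(hg))P\|_\op \leq 4\Lambda\,\ell(g)\ell(h).
\end{equation*}
The system is therefore $L$-contracting for every $L \geq 4\Lambda$.

It remains to prove (2). The operators $P\lambda(g)P$ lie in the unit ball of a real normed space of dimension $d \leq (16k)^2$. For $\delta \in (0,1]$ this ball can be partitioned into at most $(5/\delta)^d$ sets of diameter at most $\delta$. Left translation does not change $Y^{-1}Y$, so we are free to translate between the following three refinements.

First apply Lemma \ref{lem.samp} with $\epsilon:=1/4\Lambda^2$, which is allowed because $k$ is large. After translating we have a set $Y_1$ on which $\|\lambda(g)u-u\| \leq \epsilon$. By Lemma \ref{lem.tan}, $\|(1-P)\lambda(g)P\|_\op \leq 1/8\Lambda$ for $g \in Y_1$.

Secondly, pigeonhole the operators $P\lambda(g)P$ with $\delta=1/4\Lambda$. This gives $Y_2 \subset Y_1$ with $\|(\lambda(h)-\lambda(g))P\|_\op \leq 1/2\Lambda$ for all $g,h \in Y_2$. After translating we may assume that $Y_2 \subset N(1/2\Lambda)$.

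Thirdly, pigeonhole again with $\delta=\rho/2\Lambda$. By (\ref{eqn.key}) this gives $Y_3 \subset Y_2$ with $Y_3^{-1}Y_3 \subset N(\rho)$. Altogether
\begin{equation*}
|Y_3| \geq \exp(-O(k\Lambda^4))(20\Lambda)^{-d}(\rho/10\Lambda)^d|Y| \geq (\rho/2)^L|Y|
\end{equation*}
for a suitable $L=O(k^{13})$, and a left translate of $Y_3$ lies in $Y$.
\end{proof}

To apply this we use the familiar observation that small algebra norm forces large energy (see for example \cite{GS08,BG26}), together with Tao's non-commutative Balog--Szemer\'edi--Gowers theorem.

\begin{lemma}[{\cite[Theorem 5.4]{Tao08}}]\label{lem.bsg}
Suppose that $A \subset G$ is finite and non-empty, $E \geq 2$, and there are at least $|A|^3/E$ solutions to $a_1a_2^{-1}=a_3a_4^{-1}$ in $A$. Then there is some $K=E^{O(1)}$, a $K$-approximate group $B$ and some $x \in G$ with $|B| \leq K|A|$ and $|A \cap xB| \geq |A|/K$.
\end{lemma}

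\begin{corollary}\label{cor.sys}
Suppose that $f:G \to \C$ is admissible, with support $A$ and $\|f\|_{A(G)} \leq M$. Then there is some $L=O(\log^{O(1)}2M)$ and an $L$-contracting system such that
\begin{enumerate}
\item $|N(1/L)| \leq 2^L|A|$;
\item for all $\rho \in (0,1]$ there is some $x \in G$ with $|A \cap xN(\rho)| \geq (\rho/2)^L|A|$.
\end{enumerate}
\end{corollary}

\begin{proof}
Put $F:=\lambda(f)$. By H\"older's inequality
\begin{equation*}
|A| \leq \|F\|_2^2 \leq \|F\|_1^{2/3}\|F\|_4^{4/3},
\end{equation*}
so $\|FF^*\|_2^2=\|F\|_4^4 \geq |A|^3/M^2$. Since $|f| \leq M$ everywhere, there are at least $|A|^3/M^6$ solutions to $a_1a_2^{-1}=a_3a_4^{-1}$ in $A$. Take $K=(2M)^{O(1)}$, $B$ and $x$ from Lemma \ref{lem.bsg}, and apply Proposition \ref{prop.sys} to $B$ with $Y:=x^{-1}A \cap B$. The resulting set $Y'$ lies in $yN(\rho)$ for any $y \in Y'$. The powers of $K$ are absorbed by increasing $L$.
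\end{proof}

\section{The lower bound lemmas}\label{sec.lb}

This section contains the two arguments which are specific to Littlewood's problem, one for each part of Theorem \ref{thm.main}.

The first adapts the test function of McGehee, Pigno and Smith \cite{MPS81}. An order on a group supplies a notion of analytic operator, as in Arveson's subdiagonal algebras \cite{Arv67}. Since these operators do not commute, we damp the test function on both sides at each step, and use resolvents in place of exponentials.

\begin{proposition}\label{prop.ord}
Suppose that $\Gamma$ is a group, $H$ is a finite normal subgroup, and $\Gamma/H$ has a total order invariant under left and right multiplication. Suppose that $f:\Gamma \to \C$ is admissible with support $A$, and put $m:=\max_x|A \cap xH|$. Then
\begin{equation*}
\|f\|_{A(\Gamma)}=\Omega\left(\log\frac{2|A|}{m}\right).
\end{equation*}
\end{proposition}

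\begin{proof}
Pull the order back to $\Gamma$, so that $\Gamma_-:=\{g:g \leq 1\}$ is a semigroup containing $H$. Running through the cosets of $H$ in increasing order, cut an initial segment of $A$ into blocks $A_1<A_2<\dots<A_J$ with
\begin{equation*}
4^jm \leq |A_j| \leq 2\cdot 4^jm,
\end{equation*}
taking $J$ as large as possible. Then $J \geq \log_4(|A|/m)-O(1)$. As $\|f\|_{A(\Gamma)} \geq 1$, it is enough to show that $\|f\|_{A(\Gamma)} \geq \kappa J$ with $\kappa:=1/128$.

Put
\begin{equation*}
\phi_j:=\frac{1}{|A_j|}\sum_{g \in A_j}\frac{f(g)}{|f(g)|}\lambda(g),
\end{equation*}
so that $\|\phi_j\|_\op \leq 1$ and $\|\phi_j\|_2=|A_j|^{-1/2}$. Approximating the square root by a polynomial, we find a finitely supported self-adjoint $s_j \geq |\phi_j|$ with $\|s_j\|_2 \leq 2\|\phi_j\|_2$. Let
\begin{equation*}
t_j:=\sum_{g \in H}\wh{s_j}(g)\lambda(g)+2\sum_{g<1}\wh{s_j}(g)\lambda(g) \quad\text{and}\quad b_j:=(1+\kappa t_j)^{-1}.
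\end{equation*}
We have $t_j+t_j^*=2s_j \geq 0$, so the inverse exists, and expanding $\|(1+\kappa t_j)b_j\xi\|^2$ gives
\begin{equation}\label{eqn.damp}
\|b_j\xi\|^2+2\kappa\langle|\phi_j|b_j\xi,b_j\xi\rangle \leq \|\xi\|^2 \text{ for all } \xi.
\end{equation}
In particular $b_j$ is a contraction, and
\begin{equation*}
\|b_j-1\|_2 \leq \kappa\|t_j\|_2 \leq 4\kappa|A_j|^{-1/2}.
\end{equation*}
For large $n$ we have $\|1-(1+\kappa t_j)/n\|_\op<1$, so $b_j$ is a norm limit of polynomials in $t_j$ and is supported on $\Gamma_-$.

Define $a_j$ in the same way, starting from $|\phi_j^*|$ instead of $|\phi_j|$. It too is a contraction supported on $\Gamma_-$, with $\|a_j-1\|_2 \leq 4\kappa|A_j|^{-1/2}$. Moreover (\ref{eqn.damp}) holds with $a_j^*$ and $|\phi_j^*|$ in place of $b_j$ and $|\phi_j|$.

Now put $F_0:=0$ and $F_j:=a_j(F_{j-1}+2\kappa\phi_j)b_j$. We claim that $\|F_j\|_\op \leq 1$. Suppose that this holds for $j-1$, and given $\xi,\zeta$ write $\xi':=b_j\xi$ and $\zeta':=a_j^*\zeta$. The polar decomposition of $\phi_j$ gives
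\begin{equation*}
|\langle F_j\xi,\zeta\rangle| \leq \|\xi'\|\|\zeta'\|+2\kappa\langle|\phi_j|\xi',\xi'\rangle^{1/2}\langle|\phi_j^*|\zeta',\zeta'\rangle^{1/2}.
\end{equation*}
By Cauchy--Schwarz and the two forms of (\ref{eqn.damp}) this is at most $\|\xi\|\|\zeta\|$, which proves the claim.

Expanding the recurrence, $F_J=2\kappa\sum_i\psi_i$ where
\begin{equation*}
\psi_i:=\alpha_i\phi_i\beta_i,\qquad \alpha_i:=a_J\cdots a_i,\qquad \beta_i:=b_i\cdots b_J.
\end{equation*}
Telescoping, $\|\alpha_i-1\|_2$ and $\|\beta_i-1\|_2$ are both at most
\begin{equation*}
4\kappa\sum_{l \geq i}|A_l|^{-1/2} \leq 12\kappa|A_i|^{-1/2}.
\end{equation*}
Since $\psi_i-\phi_i=(\alpha_i-1)\phi_i\beta_i+\phi_i(\beta_i-1)$, H\"older's inequality gives
\begin{equation*}
\|\psi_i-\phi_i\|_1 \leq 24\kappa/|A_i|.
\end{equation*}
The operator $\psi_i$ is supported on $\Gamma_-A_i\Gamma_-$. The order is invariant on both sides, so $\wh{\psi_i}$ vanishes at every element greater than all of $A_i$. It follows that $\wh{F_J}$ vanishes on the part of $A$ beyond the last block, and that for $g \in A_j$
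\begin{equation*}
\left|\frac{\wh{F_J}(g)}{2\kappa}-\wh{\phi_j}(g)\right| \leq \sum_{i \geq j}\frac{24\kappa}{|A_i|} \leq \frac{64\kappa}{|A_j|}=\frac{1}{2|A_j|}.
\end{equation*}
We conclude that
\begin{equation*}
\|f\|_{A(\Gamma)} \geq \re\tau(\lambda(f)F_J^*)=\sum_{g \in A}\re\big(f(g)\overline{\wh{F_J}(g)}\big) \geq \kappa\sum_{j=1}^J\sum_{g \in A_j}\frac{|f(g)|}{|A_j|} \geq \kappa J. \qedhere
\end{equation*}
\end{proof}

The second result shows that non-commutativity costs a power rather than a logarithm. It combines an estimate of large sieve type with Jensen's formula.

\begin{proposition}\label{prop.heis}
Suppose that $g,h \in G$, and that $z:=[g,h]$ has infinite order and commutes with $g$ and $h$. Suppose that $f:G \to \C$ is admissible and $J \in \N$. Then the set
\begin{equation*}
\mathcal{I}:=\{(i,j) \in \{1,\dots,J\}^2:f(g^ih^j) \neq 0\}
\end{equation*}
has $|\mathcal{I}|=O(J\|f\|_{A(G)}^2)$.
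\end{proposition}

\begin{proof}
We may assume that $\mathcal{I}$ is non-empty. Taking Fourier transforms along the cosets $\langle z\rangle y$ identifies $\ell_2(G)$ with $L_2(\T;\ell_2(\langle z\rangle\backslash G))$, and turns $\lambda(z)$ into multiplication by $e(\theta)$. Since $g$ and $h$ commute with $z$, they act in the fibre at $\theta$ by unitaries $U_\theta$ and $V_\theta$, and
\begin{equation*}
U_\theta V_\theta=e(\theta)V_\theta U_\theta.
\end{equation*}
Take $v$ and $w$ as in (\ref{eqn.coeff}), with fibres $v_\theta$ and $w_\theta$, and put
\begin{equation*}
p_{ij}(\theta):=\langle U_\theta^iV_\theta^jv_\theta,w_\theta\rangle.
\end{equation*}
Then $\int_\T e(l\theta)p_{ij}(\theta)d\theta=f(g^ih^jz^l)$ for all $l \in \Z$. For $(i,j) \in \mathcal{I}$ the function $p_{ij}$ is therefore, almost everywhere, a non-zero trigonometric polynomial whose non-zero coefficients have modulus at least $1$. Jensen's formula gives
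\begin{equation}\label{eqn.jensen}
\int_\T\log|p_{ij}(\theta)|d\theta \geq 0 \text{ for all } (i,j) \in \mathcal{I}.
\end{equation}

For an upper bound, partition $\T$ into half-open arcs $I_1,\dots,I_J$ of length $1/J$. The Fej\'er kernel of order $2J$ is $O(J(1+J\|t\|_\T)^{-2})$ at $t$. Hence every complex measure $\sigma$ on $\T$ satisfies
\begin{equation}\label{eqn.sieve}
\sum_{j=1}^J\left|\int e(jt)d\sigma(t)\right|^2 \leq 2\sum_{|j| \leq 2J}\left(1-\frac{|j|}{2J}\right)\left|\int e(jt)d\sigma(t)\right|^2=O(J)\sum_{a=1}^J|\sigma|(I_a)^2.
\end{equation}
Fix $\theta$, and let $\Pi$ be the spectral measure of $V_\theta=\int_\T e(t)d\Pi(t)$. The commutation relation gives $U_\theta^i\Pi(I)U_\theta^{-i}=\Pi(I-i\theta)$. Now $p_{ij}(\theta)=\int e(jt)d\sigma_i(t)$, where $\sigma_i(I):=\langle \Pi(I)v_\theta,U_\theta^{-i}w_\theta\rangle$, and
\begin{equation*}
|\sigma_i|(I) \leq \|\Pi(I)v_\theta\|\,\|\Pi(I-i\theta)w_\theta\|.
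\end{equation*}
For each $a$, no point lies in more than
\begin{equation*}
q(\theta):=|\{0 \leq n<J:\|n\theta\|_\T \leq 1/J\}|
\end{equation*}
of the arcs $I_a-i\theta$ with $1 \leq i \leq J$. Applying (\ref{eqn.sieve}) to each $\sigma_i$, and summing first over $i$ and then over $a$, we get
\begin{equation*}
\sum_{(i,j) \in \mathcal{I}}|p_{ij}(\theta)|^2=O(J)\,q(\theta)\|v_\theta\|^2\|w_\theta\|^2.
\end{equation*}
The left hand side is at least $|\mathcal{I}|$ times the geometric mean of its terms. Taking logarithms and integrating, (\ref{eqn.jensen}) and the concavity of the logarithm give
\begin{equation*}
|\mathcal{I}|=O(J)\left(\int_\T q(\theta)d\theta\right)\left(\int_\T\|v_\theta\|\|w_\theta\|d\theta\right)^2.
\end{equation*}
The first integral is at most $1+2(J-1)/J \leq 3$, and the second is at most $\|v\|\|w\|=\|f\|_{A(G)}$.
\end{proof}

\section{Proof of the main result}\label{sec.pf}

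\begin{proof}[Proof of Theorem \ref{thm.main}]
Let $L=O(\log^{O(1)}2M)$, $\ell$ and $N(\cdot)$ be given by Corollary \ref{cor.sys}, and put $r:=1/2L$. By the corollary there is some $x_0 \in G$ with
\begin{equation}\label{eqn.dense}
|A \cap x_0N(r)| \geq (4L)^{-L}|A| \geq (8L)^{-L}|N(2r)|.
\end{equation}
The set $N(0)$ is a finite subgroup of $G$, and the contraction property gives
\begin{equation}\label{eqn.half}
\ell([g,h]) \leq \tfrac12\min\{\ell(g),\ell(h)\} \text{ for all } g,h \in N(r).
\end{equation}

We first prove (1). Let $\Gamma$ be the group generated by the finite set $N(r)$. If $g \in N(0)$ and $h \in N(r)$ then $h^{-1}gh=g[g,h] \in N(0)$ by (\ref{eqn.half}), so $N(0)$ is normal in $\Gamma$. The function $\ell$ takes finitely many values on $N(r)$. Hence, by (\ref{eqn.half}) again, every sufficiently long commutator $[[\dots[g_1,g_2],\dots],g_n]$ with entries in $N(r)$ lies in $N(0)$. It follows that $\Gamma/N(0)$ is a finitely generated nilpotent group.

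The torsion elements of such a group form a finite normal subgroup. Let $H$ be the preimage of this subgroup in $\Gamma$. Then $H$ is finite and normal, and $\Gamma/H$ is torsion-free and nilpotent. The factors of the upper central series of $\Gamma/H$ are torsion-free Abelian groups (see \cite[Chapter 5]{Rob96} for these facts). Ordering them lexicographically gives a total order on $\Gamma/H$ which is invariant on both sides.

The function $y \mapsto f(x_0y)$ on $\Gamma$ is admissible and has norm at most $M$. By Proposition \ref{prop.ord} and (\ref{eqn.dense}), there is some $x$ with
\begin{equation*}
|A \cap xH| \geq \exp(-O(M))|A \cap x_0\Gamma| \geq \exp(-O(M+L\log 4L))|A|.
\end{equation*}
Since $L\log 4L=O(\log^{O(1)}2M)=O(M)$, this proves (1).

We turn to (2). Here $G$ is torsion-free, so $N(0)$ is trivial. Put
\begin{equation*}
J:=\lceil C_0M^2(8L)^L\rceil \quad\text{and}\quad \rho:=r/2J,
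\end{equation*}
where $C_0$ is a large absolute constant. We claim that any two elements of $N(\rho)$ commute.

Suppose not, and choose non-commuting $g,h \in N(\rho)$ with $\ell(g)+\ell(h)$ minimal. Both lengths are positive, so by (\ref{eqn.half}) the element $z:=[g,h]$ is strictly shorter than each of $g$ and $h$. By minimality $z$ commutes with $g$ and with $h$. As $z \neq 1$, it has infinite order.

For $1 \leq i,j \leq J$ we have $g^ih^j \in N(r)$. So, for each such pair, every element of $A \cap x_0N(r)$ can be written as $yg^ih^j$ with $y \in x_0N(2r)$. Averaging over $y$ and using (\ref{eqn.dense}), there is some $y$ such that $yg^ih^j \in A$ for at least $(8L)^{-L}J^2$ pairs $(i,j)$. Proposition \ref{prop.heis}, applied to $f(y\,\cdot)$, gives
\begin{equation*}
(8L)^{-L}J^2=O(JM^2).
\end{equation*}
This is a contradiction when $C_0$ is large enough, and the claim follows.

The group $H$ generated by $N(\rho)$ is therefore Abelian. By Corollary \ref{cor.sys} there is some $x \in G$ with
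\begin{equation*}
|A \cap xH| \geq (\rho/2)^L|A| \geq \exp(-O(L^2\log 8L+L\log 2M))|A|.
\end{equation*}
Since $L=O(\log^{O(1)}2M)$, this is the bound in (2).
\end{proof}

\end{document}
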